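\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\tV}{\widetilde V}
\newcommand{\bP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\title[Theta Correspondence and Product-free Subsets]{On Theta Correspondence and Product-free Subsets of Finite Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

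\begin{document}

\begin{abstract}
We prove a hypercontractive inequality for the matrix coefficients of the Weil representation of a finite reductive dual pair, in every characteristic.
From it we deduce that the largest product-free subset of a finite simple classical group over $\F_q$ has density $m^{-1/2}$ up to a factor $q^{O(1)}$, where $m$ is the least index of a proper subgroup.
This determines the exponent in the problem of Babai and S\'os for classical groups of growing rank, and the order of magnitude when $q$ is bounded.
We also find the threshold for products of three sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $G$ be a classical group over $\F_q$ with natural module $V$, and let $G'$ be the isometry group of a space $W$ such that $(G,G')$ is a reductive dual pair.
The Weil representation attached to $V\otimes W$ splits as
\[
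\omega_W=\bigoplus_{\sigma\in\mathrm{Irr}(G')}\Theta(\sigma)\otimes\sigma .
\]
For $G$ symplectic and $W$ small, Gurevich and Howe \cite{GH} single out a constituent $\eta(\sigma)$ of maximal \emph{rank} in $\Theta(\sigma)$.
Pan \cite{Pan} extends $\eta$ to one-to-one correspondences for symplectic/orthogonal pairs of all sizes, and Kriz \cite{Kr} shows that $\eta$ yields all representations of low rank.

The aim of this theory, as set out in \cite{GH}, is to control the small representations, because they dominate Fourier expansions on $G$.
Counting problems about conjugacy classes involve only their characters.
Counting problems about arbitrary subsets involve their matrix coefficients, which are the subject of this paper.

\subsection{}
A basic problem of the second kind goes back to Babai and S\'os \cite{BS}.
A subset $A$ of a group is \emph{product-free} if $ab\notin A$ for all $a,b\in A$.
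For a finite simple group $S$, let $\mathrm{pf}(S)$ be the largest density of a product-free subset.
Let $m(S)$ be the least index of a proper subgroup, and $k(S)$ the least dimension of a non-trivial complex representation.
The following facts are known.
\begin{itemize}
\item $\mathrm{pf}(S)\geq c\,m(S)^{-1/2}$ for an absolute constant $c>0$ (Kedlaya \cite{Ke1}).
\item $\mathrm{pf}(S)\leq k(S)^{-1/3}$ (Gowers \cite{Go}).
\item For alternating groups the exponent $1/2$ is correct (Eberhard \cite{Eb}), and the extremal sets are known in large degree (Keevash, Lifshitz and Minzer \cite{KLM}).
\end{itemize}
For a classical group, up to bounded powers of $q$, the lower bound is $|V|^{-1/2}$ and the upper bound is $|V|^{-1/3}$.
For unitary groups, and for symplectic groups with $q$ odd, the upper bound is only $|V|^{-1/6}$.
We know of no earlier improvement of these exponents.
Which exponent is the right one?

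\subsection{}
Our main result answers this question (cf.\ Theorem~\ref{main} and Corollary~\ref{simple}).

\begin{thm*}
There are absolute constants $c,C>0$ such that every finite simple classical group $S$ over $\F_q$ satisfies
\[
c\,m(S)^{-1/2}\leq\mathrm{pf}(S)\leq q^C\,m(S)^{-1/2}.
\]
Moreover, if $A\subset S$ has density at least $q^Cm(S)^{-1/2}$, then $ab\in A$ for at least $c|A|^3/|S|$ pairs $(a,b)\in A\times A$.
\end{thm*}

So Kedlaya's bound is optimal up to a constant when $q$ is bounded.
Together with \cite{Eb}, the theorem gives $\mathrm{pf}(S)=m(S)^{-1/2+o(1)}$ along every sequence of finite simple groups whose Lie rank or alternating degree tends to infinity.
It gives nothing new in bounded rank, and we do not determine the extremal sets.

\subsection{}
For three different sets the threshold is different (cf.\ Theorem~\ref{three} and Proposition~\ref{example}).

\begin{thm*}
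Let $G$ be $\SL(V)$, $\SU(V)$, $\Sp(V)$ or $\Omega(V)$, with $\dim V$ large.
If the densities of $A_1,A_2,A_3\subset G$ have product at least $q^C|V|^{-1}$, then $A_1A_2A_3=G$.
On the other hand, there are three sets, each of density at least $q^{-C}|V|^{-1/3}$, with $A_1A_2\cap A_3=\emptyset$.
\end{thm*}

The first assertion follows from \cite{Go,NP} when $k(G)$ is of the order of $|V|$, and it doubles their exponent in the other cases.
Unbalanced triples with the same product of densities appear in \cite{Ke2}.
Our balanced example has no analogue in alternating groups, by \cite{Eb}.
It shows that a proof of the main theorem must use the fact that the three sets coincide.

\subsection{}
The main tool is an inequality valid for every $W$ (cf.\ Theorem~\ref{hyper}).
For an operator $M$ on the space of $\omega_W$ and every $k\geq1$,
\[
\Bigl(\Ex_{g\in G}\,\bigl|\Tr(M\omega_W(g)^{-1})\bigr|^{2k}\Bigr)^{1/2k}
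\leq q^{Ck(\dim W)^2}(\dim\omega_W)^{-1/2}\,\|M\|_* .
\]
The norm $\|M\|_*$ is a maximum over the isotropic subspaces of $W$.
If $W$ is anisotropic, it is the Hilbert--Schmidt norm.
We apply the inequality to the whole of $\omega_W$, so no choice of a one-to-one correspondence is needed.

\subsection{}
Hypercontractive inequalities for ``global'' functions were proved on spaces of matrices by Ellis, Kindler and Lifshitz \cite{ElKL}.
Evra, Kindler and Lifshitz \cite{EvKL} proved them on $\SL_n(q)$, where they related them to the rank of Gurevich and Howe.
Our inequality is of this kind, with a different proof that covers all classical types.
It uses the doubling construction \cite{GPR}, and its moment computation is related to that of Gross, Nezami and Walter \cite{GNW} for stabilizer states.
The plan of splitting a set into dense pieces of cosets of point stabilizers and a pseudorandom part is taken from \cite{Eb,KLM}.

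\subsection{}
Section 2 fixes notation.
Section 3 describes the Weil representations and recalls the classification of small representations.
The hypercontractive inequality is proved in Section 4.
Section 5 treats products of three sets, and Section 6 proves the main theorem.

\section{Preliminaries}

\subsection{Classical groups}
Let $\psi$ be a non-trivial additive character of $F=\F_q$.
Let $G$ be one of $\SL(V)$, $\SU(V)$, $\Sp(V)$, $\Omega(V)$, where $q$ is odd if $V$ is orthogonal of odd dimension.
Put
\[
N=\dim V,\qquad D=|V|.
\]
We assume that $N$ exceeds a large absolute constant, so $G$ is perfect.
We write $X\lesssim Y$ if $X\leq q^CY$ for an absolute constant $C$, and $X\approx Y$ if $X\lesssim Y\lesssim X$.

If $G\neq\SL(V)$, then $V$ is a space over $E=F$ or $E=\F_{q^2}$ with a non-degenerate $\epsilon$-hermitian form $\langle\,,\rangle$, linear in the first variable.
Here $\epsilon=-1$ in the symplectic case and $\epsilon=1$ otherwise.
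In the orthogonal case $\langle\,,\rangle$ is the polar form of a quadratic form $Q$.
In these three cases we put $\tV=V$.

If $G=\SL(V)$, we let $E=F\times F$, with the involution exchanging the factors, and put $\epsilon=1$ and
\[
\tV=V\oplus V^*,\qquad \langle(v,\varphi),(v',\varphi')\rangle=(\varphi'(v),\varphi(v')).
\]
A \emph{subspace} of an $E$-module means an $E$-submodule.
It is \emph{totally singular} if the form, and $Q$ when present, vanish on it.
Let $\psi_E$ be the composite of $\psi$ with the trace from $E$ to $F$.

\subsection{Points and cells}
A \emph{point} is one of the following:
\begin{itemize}
\item a line in $V$;
\item a line in $V^*$, if $G=\SL(V)$;
\item a quadratic form with polar form $\langle\,,\rangle$, if $G=\Sp(V)$ and $q$ is even.
\end{itemize}
Let $\cX$ be the set of points.
For $u\in\cX$, let $G_u$ be its stabilizer and $H_u$ the last term of the derived series of $G_u$.

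\begin{lem}\label{points}
\begin{enumerate}
\item[(i)] $|\cX|\approx|G:G_u|\approx|G:H_u|\approx D$.
\item[(ii)] If $u\neq u'$, then $|G:G_u\cap G_{u'}|\gtrsim D^2$.
\item[(iii)] $H_u$ is the semidirect product of a normal $p$-subgroup, where $p\mid q$, and a classical group $L$ from our list, of dimension at least $N-2$.
If $G$ is unitary, or symplectic with $q$ odd, then $L$ is the group of the same kind on a non-degenerate subspace of $V$.
In the other cases $L$ is linear, orthogonal, or symplectic with $q$ even.
\end{enumerate}
\end{lem}
\begin{proof}
This is the standard structure of point stabilizers \cite[Chapter 4]{KL}.
For (ii), Witt's theorem shows that the orbit of a pair of independent vectors is defined by a bounded number of equations on its Gram data, and has $\gtrsim D^2$ elements.
The same holds for the pairs formed from $V$ and $V^*$ in the linear case.
For quadratic forms, note that two of them differ by $\langle\cdot,v\rangle^2$ for some $v$, and that the orbits of an orthogonal group on non-zero vectors have size $\gtrsim D$.
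\end{proof}

Let $\mu$ be the uniform probability measure on $G$.
A \emph{cell} is a coset $e=gH_u$.
Its \emph{source} is $s(e)=u$ and its \emph{target} is $t(e)=gu$.
It is a \emph{loop} if $s(e)=t(e)$.
By Lemma~\ref{points}, there are $\lesssim1$ cells with a given source and target, and
\begin{equation}\label{cells}
\mu(e)\approx D^{-1},\qquad \mu(e\cap e')\lesssim D^{-2}\quad(e\neq e').
\end{equation}

\subsection{Fourier expansion}
All representations are unitary.
For operators, $\|\cdot\|$ is the Hilbert--Schmidt norm.
For a representation $\rho$ and a non-empty set $A\subset G$, put $\rho(A)=|A|^{-1}\sum_{a\in A}\rho(a)$.
The Plancherel formula gives
\begin{equation}\label{planch}
\sum_{\rho\in\mathrm{Irr}(G)}\dim\rho\,\|\rho(A)\|^2=\mu(A)^{-1}.
\end{equation}
Let $A_1,A_2,A_3$ have densities $\alpha_1,\alpha_2,\alpha_3>0$, and put
\[
\cN=\frac{|G|\cdot|\{(a,b)\in A_1\times A_2\mid ab\in A_3\}|}{|A_1||A_2||A_3|},\qquad
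t_\rho=\dim\rho\cdot\Tr\bigl(\rho(A_1)\rho(A_2)\rho(A_3)^*\bigr).
\]
Fourier inversion gives $\cN=1+\sum_{\rho\neq1}t_\rho$.
From (\ref{planch}) and the Cauchy--Schwarz inequality we obtain Gowers's estimate
\begin{equation}\label{gowers}
\sum_{\dim\rho\geq k}|t_\rho|\leq(k\alpha_1\alpha_2\alpha_3)^{-1/2}.
\end{equation}
Similarly, for any representation $\omega$,
\begin{equation}\label{inside}
\sum_{1\neq\rho\subset\omega}|t_\rho|\leq\dim\omega\cdot\prod_{i=1}^3\|\omega(A_i)-\omega(G)\|.
\end{equation}

\section{Weil Representations of Dual Pairs}

\subsection{Definition}\label{def}
Let $W$ be a free $E$-module of rank $w\geq 1$ with a sesquilinear form $\beta$.
Assume that
\[
\gamma(a,a')=\beta(a,a')-\epsilon\overline{\beta(a',a)}
\]
is non-degenerate.
A subspace of $W$ is \emph{isotropic} if $\gamma$ vanishes on it.
Define a bicharacter of $\tV\otimes_EW$ by
\begin{equation}\label{bichar}
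b(v\otimes a,v'\otimes a')=\psi_E\bigl(\langle v,v'\rangle\beta(a,a')\bigr).
\end{equation}
The quotient $b(x,y)/b(y,x)$ is given by the same formula with $\gamma$ in place of $\beta$, so it is non-degenerate.
By the Stone--von Neumann theorem there is a unique irreducible family of unitary operators $P_x$ with
\[
P_xP_y=b(x,y)P_{x+y}.
\]
It acts on a space $\cH$ of dimension $d=|\tV\otimes W|^{1/2}$.
Since $b$ is $G$-invariant, there are unitary operators $\omega(g)$, unique up to scalars, with
\begin{equation}\label{egorov}
\omega(g)P_x\omega(g)^{-1}=P_{gx}.
\end{equation}
This description holds in all characteristics.
If the scalars can be chosen to make $\omega$ a representation, the choice is unique, and we call $\omega$ the \emph{Weil representation} attached to $W$.

\subsection{Small representations}
We need the following Weil representations, for which see \cite{Ge}.
Those of the \emph{first kind} have dimension $D^{1/2}$, and $W$ has no non-zero isotropic subspace. They are:
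\begin{itemize}
\item the Weil representation of $\SU(V)$, with $w=1$;
\item the two Weil representations of $\Sp(V)$ for $q$ odd, with $w=1$.
\end{itemize}
Those of the \emph{second kind} have dimension $D$. They are:
\begin{itemize}
\item the permutation representation $\C[V]$ of any $G$, where $P_{(v,\varphi)}f(x)=\psi_E(\varphi(x))f(x+v)$, and $w=1$ for $\SL(V)$ and $w=2$ otherwise;
\item for $\Sp(V)$ with $q$ odd, the representation attached to the anisotropic plane;
\item for $\Sp(V)$ with $q$ even, the restriction of the Weil representation of $\SU(V\otimes\F_{q^2})$, where $W=\F_{q^2}$ has rank $2$ over $F$.
\end{itemize}
For the last item we put $\varphi(x)=\langle x,v'\rangle$ when $G\neq\SL(V)$, and in the linear case $\psi_E(\varphi(x))$ means $\psi(\varphi(x))$, in the formula for $\C[V]$ only.
For unitary groups, (\ref{egorov}) is obtained from \cite{Ge} by lifting $v$ to the Heisenberg group with a central coordinate that is a fixed multiple of $\langle v,v\rangle$.

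The next statement collects known classification results.

\begin{prop}\label{class}
Every non-trivial irreducible representation $\rho$ of $G$ satisfies one of the following:
\begin{enumerate}
\item $\rho$ occurs in a Weil representation of the first kind;
\item $\rho$ occurs in a Weil representation of the second kind, and $\dim\rho\gtrsim D$;
\item $\dim\rho\gtrsim D^{3/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\SL(V)$ and $\SU(V)$ this is the relation between level and degree in \cite[Theorem 1.3]{GLT}.
For $\Sp(V)$ with $q$ odd, a representation of rank at least $j$, where $j=2,3$, has dimension $\gtrsim D^{j/2}$ by \cite{GH}.
Those of rank $1$ and $2$ come from the $\eta$-correspondence by \cite{Kr}.
For $\Sp(V)$ with $q$ even, see \cite[Theorem 6.1]{GT}.

For $\Omega(V)$, the non-trivial characters of degree below $q^{-C}D^2$ are listed in \cite{Ng}, and all have degree $\approx D$.
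For $q$ odd they are constituents of $\C[V]$ by \cite[\S5]{LOST}.
For $q$ even there are $q+1$ of them, and $\C[V]$ has at least this many distinct non-trivial constituents.
Indeed, the action on vectors with $Q(v)=1$ is multiplicity-free of rank $q+1$, and its character has inner product $2$ with that of the rank $3$ action on singular lines.
\end{proof}

We call $\rho$ \emph{middle} if it satisfies (2).
There are $\lesssim1$ middle representations.

\begin{lem}\label{parity}
Weil representations of the first and second kinds have no common constituent.
\end{lem}
\begin{proof}
Otherwise some Weil representation with $w=3$ has a $G$-fixed unit vector $\theta$.
Its restriction to the group of a non-degenerate subspace of $V$ is a multiple of the corresponding Weil representation.
So we may assume that $V=X\oplus X'$ with $X,X'$ totally singular.

The Schr\"odinger model for $X$ has a basis indexed by the linear maps $X\to W$.
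The unipotent radical of the stabilizer of $X$ acts on a basis vector through the character given by the pull-back of $\gamma$.
Hence $\theta$ is supported on maps with isotropic image.
This image has dimension at most one, so there are $\lesssim|X|$ such maps.
The same holds for $X'$.
The transition matrix between the two bases has entries of modulus $|X|^{-3/2}$.
Therefore $1=\langle\theta,\theta\rangle\lesssim|X|^{-3/2}|X|$, which is false for large $N$.
\end{proof}

\begin{cor}\label{restrict}
If $\rho$ is middle and $u\in\cX$, then every non-trivial irreducible constituent $\sigma$ of $\rho|_{H_u}$ has dimension $\gtrsim D$.
\end{cor}
\begin{proof}
Since $H_u$ is perfect, $\sigma$ is non-trivial on the subgroup $L$ of Lemma~\ref{points}(iii).
Apply Proposition~\ref{class} to a non-trivial constituent of $\sigma|_L$.
If $L$ has Weil representations of the first kind, then $\rho|_L$ lies in a multiple of one of the second kind, so case (1) is excluded by Lemma~\ref{parity}.
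\end{proof}

\subsection{Isotropic subspaces and points}
Let $\omega$ be of the second kind, and let $R\neq0$ be an isotropic subspace of $W$.
The operators $P_x$ for $x\in\tV\otimes R$ commute, and there are $D=\dim\cH$ of them.
Their joint eigenspaces are lines, which $G$ permutes by (\ref{egorov}).

\begin{lem}\label{eigen}
The stabilizer of such a line is either $G$, or lies between $H_u$ and $G_u$ for some point $u$.
\end{lem}
\begin{proof}
The lines correspond to the functions $\chi$ on $\tV\otimes R$ with $\chi(x)\chi(y)=b(x,y)\chi(x+y)$.
If one such function is $G$-invariant, they form a $G$-set isomorphic to $V$ or $V^*$, and we are done.

In the linear case $b=1$ on $\tV\otimes R$, and we take $\chi=1$.
Otherwise $R=Er$, and $c=\beta(r,r)$ satisfies $c=\epsilon\bar c$.
We take $\chi(v\otimes r)=\psi(-cQ(v))$ in the orthogonal case, $\chi(v\otimes r)=\psi(-c\langle v,v\rangle)$ in the unitary case, and $\chi=1$ if $c=0$.
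There remains the symplectic case with $q$ even and $c\neq0$.
Then the functions are exactly $\psi(cQ(v))$, where $Q$ runs over the quadratic forms with polar form $\langle\,,\rangle$.
\end{proof}

\section{A Hypercontractive Inequality}
In the first three subsections $W$ is arbitrary, and $\omega(g)$ denotes any unitary operator satisfying (\ref{egorov}).

\subsection{Doubling}
Let $Y=\tV\oplus\tV$, with the forms of the first summand multiplied by $-1$.
For $z=(x,y)\in Y\otimes W$, define a unitary operator on the Hilbert space $\End(\cH)$ by
\[
\bP_zM=P_yMP_x^{*}.
\]
These operators multiply by the rule of Subsection~\ref{def}, with $Y$ in place of $\tV$.
For a subspace $R\subset W$, the $\bP_z$ with $z\in Y\otimes R$ commute if and only if $R$ is isotropic.
Define
\[
\|M\|_*=\max_{R,\Pi}\ |\tV\otimes R|^{1/2}\,\|\Pi M\|.
\]
Here $R$ runs over the isotropic subspaces of $W$, including $0$, and $\Pi$ over the projections onto joint eigenspaces of $Y\otimes R$.

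For $z=(z_1,\dots,z_k)\in Y\otimes W^k$ we write $\bP_z=\bP_{z_1}\otimes\cdots\otimes\bP_{z_k}$.
We give $W^k$ the orthogonal sum of the forms.

\subsection{Tensor powers}

\begin{lem}\label{peel}
Let $U\subset W^k$ be isotropic, and let $\Pi$ be the projection onto a joint eigenspace of $Y\otimes U$. Then
\[
\|\Pi M^{\otimes k}\|^2\leq|\tV\otimes U|^{-1}\|M\|_*^{2k}.
\]
\end{lem}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial.
Let $U'=U\cap W^{k-1}$, and let $U''\subset W$ be the projection of $U$ to the last factor.
There is a joint eigenprojection $\Pi'$ of $Y\otimes U'$ with $\Pi=\Pi(\Pi'\otimes1)$.
Since $|\tV\otimes U|=|\tV\otimes U'||\tV\otimes U''|$, it is enough to show that
\begin{equation}\label{step}
|\langle\theta,\xi\otimes M\rangle|^2\leq|\tV\otimes U''|^{-1}\|M\|_*^2
\end{equation}
for all unit vectors $\theta$ in the range of $\Pi$ and $\xi\in\End(\cH)^{\otimes(k-1)}$.

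Let $R$ be the radical of $\gamma$ on $U''$.
Let $T$ be the average over $y\in Y\otimes U''$ of the rank one operators $\langle\cdot,\bP_yM\rangle\bP_yM$.
It is positive semidefinite and commutes with these $\bP_y$.
On the range of an eigenprojection $\Pi_0$ of $Y\otimes R$, its trace is $\|\Pi_0M\|^2$.
Every irreducible subspace for the $\bP_y$ has dimension
\[
|Y\otimes U'':Y\otimes R|^{1/2}=|\tV\otimes U''|/|\tV\otimes R|.
\]
So the non-zero eigenspaces of $T$ on that range have at least this dimension.
As $\|\Pi_0M\|^2\leq|\tV\otimes R|^{-1}\|M\|_*^2$, all eigenvalues of $T$ are at most $|\tV\otimes U''|^{-1}\|M\|_*^2$.

Now define a positive semidefinite operator $\varrho$ of trace $1$ by
\[
\langle\varrho M',M'\rangle=\sum_i|\langle\theta,\xi_i\otimes M'\rangle|^2,
\]
where $(\xi_i)$ is any orthonormal basis.
For each $y\in Y\otimes U''$, the vector $\theta$ is an eigenvector of some $\bP_{z'}\otimes\bP_y$.
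Hence $\langle\varrho\bP_yM,\bP_yM\rangle=\langle\varrho M,M\rangle$.
Averaging over $y$ gives $\langle\varrho M,M\rangle=\Tr(\varrho T)$, and (\ref{step}) follows.
\end{proof}

Write $z\in Y\otimes W^k$ as $\sum_iy_i\otimes e_i$ in a fixed basis $(e_i)$ of $W^k$.
A \emph{phase} is a function
\[
\phi(z)=\psi_E\Bigl(\sum_{i,j}c_{ij}\langle y_i,y_j\rangle\Bigr)\psi\Bigl(\sum_ic_iQ(y_i)\Bigr),\qquad c_{ij}\in E,\ c_i\in F,
\]
where the second factor is present only in the orthogonal case.

\begin{lem}\label{gauss}
Let $U\subset W^k$ be any subspace, $\phi$ a phase, and $Z=\sum_{z\in Y\otimes U}\phi(z)\bP_z$. Then
\[
|\langle ZM^{\otimes k},M^{\otimes k}\rangle|\leq|\tV\otimes U|\,\|M\|_*^{2k}.
\]
\end{lem}
\begin{proof}
Put $O_z=\phi(z)\bP_z$.
Then $O_zO_{z'}=\kappa(z,z')O_{z+z'}$, where $\kappa$ has the form (\ref{bichar}) for some sesquilinear form on $W^k$.
So the left and right radicals of $\kappa$ on $Y\otimes U$ are $Y\otimes U_1$ and $Y\otimes U_2$ for subspaces $U_1,U_2\subset U$, and they have the same order.
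On each of them $z\mapsto O_z$ is a representation.
Thus $U_i$ is isotropic, and the average $\Pi_i$ of $O_z$ over $Y\otimes U_i$ is a joint eigenprojection.
We have $\Pi_1Z=Z$ and
\[
Z^*Z=\sum_{y\in Y\otimes U}O_y\sum_{z\in Y\otimes U}\kappa(z,y)^{-1}=|Y\otimes U|\,|Y\otimes U_2|\,\Pi_2 .
\]
Hence $Z=\Pi_1Z\Pi_2$, and $Z$ has operator norm at most $|\tV\otimes U||\tV\otimes U_2|$.
Apply Lemma~\ref{peel} to $\Pi_1$ and $\Pi_2$.
\end{proof}

\subsection{Moments of matrix coefficients}

\begin{thm}\label{hyper}
There is an absolute constant $C$ such that, for all $k\geq1$ and $M\in\End(\cH)$,
\[
\Bigl(\Ex_{g\in G}|\langle M,\omega(g)\rangle|^{2k}\Bigr)^{1/2k}\leq q^{Ckw^2}d^{-1/2}\|M\|_* .
\]
\end{thm}
\begin{proof}
Let $\cL$ be the set of totally singular subspaces of $Y$ that are free of rank $N$.
In the linear, unitary, symplectic and orthogonal cases, $|\cL|$ equals respectively
\begin{equation}\label{count}
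\binom{2N}{N}_q,\qquad\prod_{i=1}^N(q^{2i-1}+1),\qquad\prod_{i=1}^N(q^i+1),\qquad\prod_{i=0}^{N-1}(q^i+1).
\end{equation}
In particular $|\cL|\lesssim|G|$.
For $\Lambda\in\cL$, the operator $p_\Lambda=d^{-2}\sum_{z\in\Lambda\otimes W}\bP_z$ is an orthogonal projection.
The graph $\Lambda_g$ of $g\in G$ belongs to $\cL$, and $p_{\Lambda_g}$ fixes $\omega(g)$ by (\ref{egorov}).
So $|\langle M,\omega(g)\rangle|^2\leq d\,\|p_{\Lambda_g}M\|^2$, and
\begin{equation}\label{moment}
\Ex_g|\langle M,\omega(g)\rangle|^{2k}\lesssim d^k\,\Ex_{\Lambda\in\cL}\|p_\Lambda M\|^{2k}
=d^{-k}\sum_{z\in Y\otimes W^k}\pi(z)\langle\bP_zM^{\otimes k},M^{\otimes k}\rangle.
\end{equation}
Here $\pi(z)$ is the probability that a random $\Lambda$ contains the span of the coordinates $y_i$ of $z$.

Let $U(z)$ be the smallest subspace of $W^k$ with $z\in Y\otimes U(z)$.
It is isomorphic to that span as an $E$-module.
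If the span is not totally singular, then $\pi(z)=0$.
Otherwise, by Witt's theorem, $\pi(z)=p(U(z))$ for a function $p$ that depends only on the isomorphism class of $U(z)$.
A non-zero value of $p$ is a quotient of two numbers of the form (\ref{count}).
In the linear case its numerator is $\binom{2N-j_1-j_2}{N-j_1}_q$, where $j_1,j_2$ are the dimensions of the two components of $U(z)$.
In every case we get
\[
p(U)\leq q^{O(k^2w^2)}|\tV\otimes U|^{-1}.
\]

The average of $\phi(z)$ over all phases is $1$ if the span is totally singular, and $0$ otherwise.
M\"obius inversion in the lattice of subspaces of $W^k$ now gives
\[
\pi(z)=\Ex_\phi\,\phi(z)\sum_{U:\ z\in Y\otimes U}a(U),\qquad a(U)=\sum_{U'\supset U}\operatorname{M\ddot ob}(U,U')\,p(U').
\]
The size of this lattice and the values of its M\"obius function are at most $q^{O(k^2w^2)}$.
Hence $|a(U)|\leq q^{O(k^2w^2)}|\tV\otimes U|^{-1}$.
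Substitute into (\ref{moment}) and apply Lemma~\ref{gauss} to each pair $(U,\phi)$.
\end{proof}

\subsection{Application to subsets}
For a set $A$ of density $\alpha>0$, let
\[
r(A)=\max_e\frac{\mu(A\cap e)}{\alpha\,\mu(e)}\geq1,
\]
the maximum being over all cells.

\begin{cor}\label{level}
Put $M=\omega(A)-\omega(G)$.
\begin{enumerate}
\item[(i)] If $\omega$ is of the first kind, then $D^{1/2}\|M\|^2\lesssim\alpha^{-1/15}$.
\item[(ii)] If $\omega$ is of the second kind, then $D\|M\|^2\lesssim\alpha^{-1/15}+\alpha^{-1/30}r(A)$.
\end{enumerate}
\end{cor}
\begin{proof}
We have $\langle M,\omega(G)\rangle=0$.
H\"older's inequality and Theorem~\ref{hyper} with $k=15$ give
\begin{equation}\label{holder}
\|M\|^2=\Ex_{g\in A}\langle M,\omega(g)\rangle\lesssim\alpha^{-1/30}d^{-1/2}\|M\|_* .
\end{equation}
In case (i) we have $\|M\|_*=\|M\|$, and the assertion follows.

In case (ii), let $R\neq0$ be isotropic, and choose unit vectors $\xi$ in the eigenlines of $\tV\otimes R$.
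The joint eigenspaces of $Y\otimes R$ are spanned by the matrix units of this basis.
If the line of $\xi$ is $G$-stable, then $\xi$ is $G$-fixed and $M\xi=0$.
Otherwise, by Lemma~\ref{eigen}, the elements sending this line to the line of $\xi'$ form a union of $\lesssim1$ cells.
So $|\langle M\xi,\xi'\rangle|\lesssim r(A)/D$.
Therefore $d^{-1/2}\|M\|_*\lesssim D^{-1/2}\|M\|+r(A)/D$, and (ii) follows from (\ref{holder}).
\end{proof}

By (\ref{inside}) and Corollary~\ref{level}(i), the representations in case (1) of Proposition~\ref{class} satisfy
\begin{equation}\label{first}
\sum_{\rho\text{ in case (1)}}|t_\rho|\lesssim D^{-1/4}(\alpha_1\alpha_2\alpha_3)^{-1/30}.
\end{equation}

\section{Products of Three Subsets}

\subsection{The mixing threshold}

\begin{thm}\label{three}
If $\alpha_1\alpha_2\alpha_3=K/D$ with $K\geq1$, then $|\cN-1|\lesssim K^{-1/4}$.
In particular, there is an absolute constant $C$ such that $A_1A_2A_3=G$ whenever $K\geq q^C$.
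\end{thm}
\begin{proof}
The right side of (\ref{first}) is at most $K^{-1/4}$.
All other non-trivial representations have dimension $\gtrsim D$, so they contribute $\lesssim K^{-1/2}$ by (\ref{gowers}).
For the last assertion, apply this to $A_1,A_2,gA_3^{-1}$ for each $g\in G$.
\end{proof}

\subsection{An example at the threshold}

\begin{prop}\label{example}
There are sets $A_1,A_2,A_3\subset G$, each of density $\gtrsim D^{-1/3}$, such that $A_1A_2\cap A_3=\emptyset$.
\end{prop}
\begin{proof}
Let $X$ be a space of linear functionals on $V$ with $|X|\approx D^{1/3}$.
If $V$ has a form, take $X$ to correspond to a totally singular subspace.
Let $X^\perp\subset V$ be its annihilator, and choose $y\notin X^\perp$.
Fix a non-zero singular vector $v$, every vector being regarded as singular in the linear case.
Put
\begin{gather*}
A_1=\{a\mid av\in X^\perp\},\qquad A_2=\{b\mid b^{-1}v\in y+X^\perp\},\\
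A_3=\{c\mid c(y+X^\perp)\cap X^\perp=\emptyset\}.
\end{gather*}
The element $ab$ sends $b^{-1}v$ to $av$, so $A_1A_2\cap A_3=\emptyset$.
Each of $X^\perp$ and $y+X^\perp$ contains $\gtrsim D/|X|$ non-zero singular vectors.
Hence $A_1$ and $A_2$ have density $\gtrsim|X|^{-1}$.

Let $n(c)$ be the number of $\varphi\in X$ such that $\varphi\circ c\in X$ and $\varphi(cy)\neq0$.
If $n(c)>0$, then $c\in A_3$.
The non-zero elements of $X$ lie in one $G$-orbit, of size $\approx D$, and orbits of independent pairs have size $\gtrsim D^2$.
Thus
\[
\Ex\,n\gtrsim|X|^2/D,\qquad \Ex\,n^2\lesssim|X|^2/D+|X|^4/D^2.
\]
So $\mu(A_3)\geq(\Ex\,n)^2/\Ex\,n^2\gtrsim D^{-1/3}$.
\end{proof}

\section{Product-free Subsets}

\subsection{Middle representations}
Let $\rho$ be a middle representation.
Put $\Pi_u=\rho(H_u)$, the projection onto the $H_u$-fixed vectors.
For a cell $e=gH_u$ we have
\begin{equation}\label{rhoe}
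\rho(e)=\Pi_{t(e)}\,\rho(g)\,\Pi_{s(e)}.
\end{equation}

\begin{lem}\label{middle}
\begin{enumerate}
\item[(i)] $\|\Pi_u\|\lesssim1$, and $\sum_{u\in\cX}\Pi_u$ is a scalar $\lesssim1$.
\item[(ii)] If $u\neq u'$, then $\|\Pi_u\Pi_{u'}\|\lesssim D^{-1/2}$.
\item[(iii)] If $B$ is a subset of a cell $e$ and $\mu(B)=\delta\mu(e)>0$, then $\|\rho(B)-\rho(e)\|\lesssim(\delta D)^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Frobenius reciprocity gives $\Tr\Pi_u\leq|G:H_u|/\dim\rho\lesssim1$.
The sum is a scalar by Schur's lemma, and we estimate it by taking the trace.

(ii) The number $\|\Pi_u\Pi_{u'}\|^2=\Tr(\Pi_u\Pi_{u'})$ is constant as $u'$ runs over an $H_u$-orbit.
This orbit has $\gtrsim D$ elements by Lemma~\ref{points}.
The sum over all $u'$ is $\lesssim1$ by (i).

(iii) After a translation, $e=H_u$.
Write $\rho|_{H_u}=\bigoplus m_\sigma\sigma$.
For $\sigma\neq1$, Corollary~\ref{restrict} gives $m_\sigma\lesssim1$ and $\dim\sigma\gtrsim D$.
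By the Plancherel formula for $H_u$,
\[
\|\rho(B)-\rho(e)\|^2=\sum_{\sigma\neq1}m_\sigma\|\sigma(B)\|^2\lesssim D^{-1}\delta^{-1}.\qedhere
\]
\end{proof}

\subsection{Heavy cells}
In this subsection and the next, $A\subset G$ has density
\[
\alpha=KD^{-1/2},\qquad q^\kappa\leq K\leq D^{1/100},
\]
where $\kappa$ is a sufficiently large absolute constant.
The constants implicit in $\lesssim$ do not depend on $\kappa$.

If $A_1,A_2,A_3$ have densities at least $\alpha/128$, then (\ref{gowers}) and (\ref{first}) give
\begin{equation}\label{rest}
|\cN-1|\lesssim K^{-3/2}+D^{-1/5}+\sum_{\rho\text{ middle}}|t_\rho|.
\end{equation}
Call a cell $e$ \emph{heavy} if $\mu(A\cap e)\geq D^{-1/5}\mu(e)$.
Let $A^\circ$ be the set of elements of $A$ lying in no heavy cell.

\begin{lem}\label{light}
If $\mu(A^\circ)\geq\alpha/2$, then $|\cN-1|\lesssim K^{-1/2}$ for $A_1=A_2=A_3=A^\circ$.
\end{lem}
\begin{proof}
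We have $r(A^\circ)\leq2D^{3/10}$.
For $\omega$ of the second kind, Corollary~\ref{level}(ii) gives $D\|\omega(A^\circ)-\omega(G)\|^2\lesssim D^{19/60}$.
By (\ref{inside}) the middle representations contribute $\lesssim D^{-1/40}$.
Now use (\ref{rest}).
\end{proof}

Suppose from now on that $\mu(A^\circ)<\alpha/2$, and let $\cE$ be the set of heavy cells.
If there were $n=\lceil D^{3/4}\rceil$ of them, inclusion--exclusion and (\ref{cells}) would give
\[
\alpha\geq q^{-C}nD^{-6/5}-q^Cn^2D^{-2}>D^{-49/100}\geq\alpha.
\]
So $|\cE|\leq D^{3/4}$.

For $e\in\cE$, let $B_e$ be the set of elements of $A\cap e$ lying in no other heavy cell.
By (\ref{cells}), the other heavy cells cover a proportion $\lesssim D^{-1/4}$ of $e$.
Hence $\mu(B_e)\geq\frac12\mu(A\cap e)$.
The sets $B_e$ are disjoint, and
\begin{equation}\label{pieces}
\delta_e:=\frac{\mu(B_e)}{\mu(e)}\geq\tfrac12D^{-1/5},\qquad\sum_{e\in\cE}\mu(B_e)\geq\frac\alpha4.
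\end{equation}
We call $\mu(B_e)$ the \emph{weight} of $e$.

\subsection{Three families of cells}
For families $\cF_1,\cF_2,\cF_3\subset\cE$ we put
\[
A_i=\bigcup_{e\in\cF_i}B_e,\qquad p_i(e)=\mu(B_e)/\mu(A_i)\quad(e\in\cF_i).
\]
Let $m_1$ be the distribution of $t(e)$ under $p_1$, and $m_2$ the distribution of $s(e)$ under $p_2$.

\begin{lem}\label{select}
The families can be chosen so that $\mu(A_i)\geq\alpha/128$ for each $i$ and the following hold.
\begin{enumerate}
\item[(a)] For some $\delta\geq\frac12D^{-1/5}$, we have $\delta_e\geq\delta$ on $\cF_1\cup\cF_2$ and $\delta_e\leq\delta$ on $\cF_3$.
\item[(b)] If $e\in\cF_1$, $e'\in\cF_2$ and $s(e)=t(e')$, then $e$ or $e'$ is a loop.
\item[(c)] $\bigl(\sum_um_1(u)^2\bigr)\bigl(\sum_um_2(u)^2\bigr)\lesssim D^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Colour the points red or blue at random.
Keep the loops, and the cells with red source and blue target.
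For some colouring, the family $\cE_1$ so obtained has weight at least $\alpha/16$.
We shall choose all three families inside $\cE_1$, which ensures (b).

Let $\delta$ be a weighted median of $\delta_e$ on $\cE_1$, and put
\[
\cF_3=\{e\in\cE_1\mid\delta_e\leq\delta\},\qquad\cE_2=\{e\in\cE_1\mid\delta_e\geq\delta\}.
\]
Both have weight at least $\alpha/32$.
We shall choose $\cF_1,\cF_2\subset\cE_2$, which ensures (a).

Let $\alpha\,\mathrm{out}(u)$ and $\alpha\,\mathrm{in}(u)$ be the total weights of the cells of $\cE_2$ with source $u$ and with target $u$ respectively.
Each of the functions $\mathrm{out}$ and $\mathrm{in}$ has sum at most $1$.
Let $x>0$ be a weighted median of $\mathrm{out}(s(e))$ on $\cE_2$, and put
\begin{align*}
\cF_2&=\{e\in\cE_2\mid\mathrm{out}(s(e))\leq x\},\\
\cF_1&=\{e\in\cE_2\mid\mathrm{out}(s(e))\geq x,\ \mathrm{in}(t(e))\leq x^{-1}D^{-1/2}\}.
\end{align*}
The family $\cF_2$ has weight at least $\alpha/64$.
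There are at most $x^{-1}\cdot xD^{1/2}=D^{1/2}$ pairs $(u,u')$ with $\mathrm{out}(u)\geq x$ and $\mathrm{in}(u')>x^{-1}D^{-1/2}$.
The cells joining such pairs have total weight $\lesssim D^{-1/2}=\alpha/K$.
As $\kappa$ is large, $\cF_1$ has weight at least $\alpha/128$.

Finally, $m_1\leq128x^{-1}D^{-1/2}$ and $m_2\leq64x$ everywhere.
Since $m_1$ and $m_2$ are probability distributions, (c) follows.
\end{proof}

\begin{lem}\label{heavy}
For these sets $A_1,A_2,A_3$ we have $|\cN-1|\lesssim K^{-1/2}$.
\end{lem}
\begin{proof}
By (\ref{rest}) it suffices to show that $|t_\rho|\lesssim K^{-1/2}$ for each middle $\rho$.
Write
\[
T_i=\rho(A_i)=S_i+R_i,\qquad S_i=\sum_{e\in\cF_i}p_i(e)\rho(e).
\]
Then
\begin{equation}\label{split}
\Tr(T_1T_2T_3^*)=\Tr(R_1T_2T_3^*)+\Tr(S_1R_2T_3^*)+\Tr(S_1S_2T_3^*).
\end{equation}

We begin with the first two terms.
By (\ref{planch}) we have $\|T_i\|\lesssim(\alpha D)^{-1/2}$.
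Lemma~\ref{middle}(iii), together with (a) and (\ref{pieces}), gives
\[
\|R_1\|,\|R_2\|\lesssim(\delta D)^{-1/2}\lesssim D^{-2/5},\qquad\|R_3\|\lesssim D^{-2/5}.
\]
In particular $\|S_1\|\lesssim(\alpha D)^{-1/2}$.

The operator $S_3$ is the Fourier coefficient at $\rho$ of the function $f=\sum_ep_3(e)1_e/\mu(e)$.
By (\ref{cells}) and (a),
\[
\Ex f^2\lesssim1+\max_{e\in\cF_3}\frac{p_3(e)}{\mu(e)}\lesssim\frac\delta\alpha.
\]
So the Plancherel formula gives $\|S_3\|^2\lesssim\delta/(\alpha D)$.
Since $\delta/(\alpha D)\geq D^{-4/5}$, we also have $\|T_3\|^2\lesssim\delta/(\alpha D)$.
Therefore each of the first two terms of (\ref{split}), multiplied by $\dim\rho\leq D$, has modulus
\[
\lesssim D\cdot(\delta D)^{-1/2}\cdot(\alpha D)^{-1/2}\cdot\Bigl(\frac{\delta}{\alpha D}\Bigr)^{1/2}=\frac1K.
\]

For the third term, put $y(u,u')=\|\Pi_uT_3\Pi_{u'}\|$.
By Lemma~\ref{middle}(i),
\begin{equation}\label{ysum}
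\sum_{u,u'}y(u,u')^2\lesssim\|T_3\|^2\lesssim(\alpha D)^{-1}.
\end{equation}
A proportion $\lesssim(\alpha D)^{-1}\leq D^{-1/2}$ of the elements $c\in A_3$ send $u'$ to $u$.
So Lemma~\ref{middle}(i) and (ii) give
\begin{equation}\label{ymax}
y(u,u')\leq\Ex_{c\in A_3}\|\Pi_u\Pi_{cu'}\|\lesssim D^{-1/2}.
\end{equation}
From (\ref{rhoe}) we obtain
\[
|\Tr(S_1S_2T_3^*)|\leq\sum_{e\in\cF_1}\sum_{e'\in\cF_2}p_1(e)p_2(e')\,\|\Pi_{s(e)}\Pi_{t(e')}\|\;y(t(e),s(e')).
\]

Consider first the pairs with $s(e)=t(e')$.
By (b), one of the two cells is a loop, at a point determined by the other.
There are $\lesssim1$ loops at each point, and $p_i\lesssim(\alpha D)^{-1}$ everywhere.
So these pairs have total probability $\lesssim(\alpha D)^{-1}$.
By (\ref{ymax}) they contribute $\lesssim(\alpha D)^{-1}D^{-1/2}=K^{-1}D^{-1}$.

For the other pairs, Lemma~\ref{middle}(ii) applies.
By the Cauchy--Schwarz inequality, (c) and (\ref{ysum}), they contribute
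\[
\lesssim D^{-1/2}\sum_{u,u'}m_1(u)m_2(u')y(u,u')\lesssim D^{-1/2}D^{-1/4}(\alpha D)^{-1/2}=K^{-1/2}D^{-1}.
\]
Multiplying by $\dim\rho\leq D$ completes the proof.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
There are absolute constants $c,C>0$ with the following property.
Let $G$ be $\SL(V)$, $\SU(V)$, $\Sp(V)$ or $\Omega(V)$ as above, of any dimension.
If $A\subset G$ and $\mu(A)\geq q^C|V|^{-1/2}$, then
\[
|\{(a,b)\in A\times A\mid ab\in A\}|\geq c\,|A|^3/|G|.
\]
\end{thm}
\begin{proof}
Fix $\kappa$ so large that Lemma~\ref{select} holds and the bounds in Lemmas~\ref{light} and~\ref{heavy} are at most $1/2$.
Take $C\geq\kappa$ so large that the hypothesis is vacuous unless $N$ is as large as we have required and $2q^\kappa\leq D^{1/100}$.

Put $n_0=\lceil q^\kappa D^{-1/2}|G|\rceil$, and let $A'\subset A$ be any subset with $n_0$ elements.
By Lemma~\ref{light} or Lemma~\ref{heavy}, the set $A'$ contains three subsets, each of size at least $n_0/128$, with $\cN\geq1/2$.
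So $ab\in A'$ for at least $2^{-22}n_0^3/|G|$ pairs $(a,b)\in A'\times A'$.
For at most $3n_0$ of them the elements $a,b,ab$ are not distinct.
Since $n_0^2/|G|\geq|G|/D$ is large, at least $2^{-23}n_0^3/|G|$ pairs remain.

Three distinct elements of $A$ lie in a uniformly random $A'$ with probability at most $(n_0/|A|)^3$.
Averaging over $A'$ proves the theorem with $c=2^{-23}$.
\end{proof}

\begin{cor}\label{simple}
Let $S$ be a finite simple classical group over $\F_q$. Then
\[
c\,m(S)^{-1/2}\leq\mathrm{pf}(S)\leq q^Cm(S)^{-1/2}.
\]
Every $A\subset S$ of density at least $q^Cm(S)^{-1/2}$ contains $ab$ for at least $c|A|^3/|S|$ pairs $(a,b)\in A\times A$.
\end{cor}
\begin{proof}
Write $S=G/Z(G)$ with $G$ as above.
The action on the lines of $V$ shows that $m(S)\leq|V|$.
Apply Theorem~\ref{main} to the inverse image of $A$ in $G$.
This gives the last assertion and the upper bound.
The lower bound is Kedlaya's theorem \cite{Ke1}.
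\end{proof}

\end{document}
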